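\documentclass[11pt,a4paper,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newtheorem{remark}[thm]{Remark}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\E{{\mathbf E}}
\def\Pr{{\mathbf P}}
\def\Ex{{\mathcal E}}
\def\Rc{{\mathcal R}}
\def\Cc{{\mathcal C}}
\def\Kc{{\mathcal K}}
\def\Ac{{\mathcal A}}
\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\fc{{\mathfrak c}}
\def\eps{\varepsilon}
\def\pf{\noindent{\bf Proof. }}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{Excess entropy and the isomorphism problem for random walk in random scenery}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we study the isomorphism problem for recurrent random walk in random scenery, a basic example of a generalized divide and color model with infinite clusters.

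The excess entropy of a stationary process is the entropy of $n$ consecutive symbols minus $n$ times the entropy rate. For a recurrent random walk on $\Z^d$ in a stationary scenery of entropy $h>0$, it is asymptotic to $hr_n$, where $r_n$ is the expected size of the range. We prove that no process having this one as a factor has asymptotically smaller excess entropy, provided that the logarithm of the step length has a moment of order larger than $2/d$. Hence $hr_n$ is, up to asymptotic equivalence, an isomorphism invariant. The invariance of scenery entropy was proved by Austin for diffusive walks on the line; it is new for simple random walk in the plane and for walks with infinite variance.

Under the same moment condition, random walk in a nonconstant i.i.d.\ scenery is Bernoulli if and only if the walk is transient. We show that the exponent $2/d$ cannot be lowered, by constructing recurrent walks for which the process is Bernoulli. Finally, for every recurrent walk of finite variance, including planar simple random walk, we prove that the two-valued color process alone, without the steps, is not Bernoulli.
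\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

A generalized divide and color model, in the sense of Steif and Tykesson \cite{ST}, is obtained by sampling a random equivalence relation (RER) and giving independent colors to its clusters. They showed that a Bernoulli RER with finite clusters yields a Bernoulli color process, and that this can fail when the clusters are infinite. Their example is random walk in random scenery, which since Kalikow's work \cite{Kal} has been the standard natural example of a $K$-automorphism that is not Bernoulli.

Two questions then arise. For which random walks is the Bernoulli property lost? When it is lost, what does the resulting system, viewed up to isomorphism, remember about the coloring? Kolmogorov--Sinai entropy does not help here, since for a recurrent walk the scenery only contributes a sublinear term to the entropy of $n$ symbols.

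In this paper, we show that this sublinear term is itself an invariant, because the natural generator makes it as small as possible. This answers the first question under a tail condition with a sharp exponent, and it shows that the system remembers the entropy of the scenery. The proof is short and uses no limit theorem for the walk. A second argument deals with the case where one observes the colors but not the steps.

\subsection{Definitions and notation}

Let $X=(X_t)_{t\in\Z}$ be i.i.d.\ with a law $\mu$ on $\Z^d$. We always assume that the support of $\mu$ generates the group $\Z^d$, so that a recurrent walk has $d\le2$ and visits every site. The walk is given by $S_0=0$ and $S_t-S_{t-1}=X_t$. The \emph{scenery} $\xi=(\xi(x))_{x\in\Z^d}$ is a stationary random field with values in a finite set $\mathbb A$, independent of $X$. Its entropy per site is denoted by $h$. We write $\xi_B$ for its restriction to $B$, and $(\theta_z\xi)(x)=\xi(x+z)$. Let
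$$
Y_t:=\xi(S_t),\qquad Z_t:=(X_t,Y_t).
$$
We call $Z$ \emph{random walk in random scenery} (it is also known as the generalized $TT^{-1}$-process) and $Y$ the \emph{color process}.

Let $\pi$ be the partition of $\Z$ in which $s$ and $t$ belong to the same cluster when $S_s=S_t$, and let $\nu$ be its law. Suppose that $\xi$ is i.i.d.\ and $\{0,1\}$-valued with density $p\in(0,1)$. Then, in the notation of \cite{ST}, $Y$ has law $\Phi_p(\nu)$ and $(\pi,Y)$ has law $\Pr_{\nu,p}$. In all cases, $Y$ is a factor of $(\pi,Y)$, which is a factor of $Z$. A system is \emph{Bernoulli} if it is isomorphic to an i.i.d.\ process; by Ornstein's theory \cite{Orn}, this property passes to factors.

We let $\ell_n(x)$ be the number of $t\in[0,n)$ with $S_t=x$, and
$$
\Rc_n:=\{S_0,\dots,S_{n-1}\},\qquad r_n:=\E|\Rc_n|,
$$
$$
p_t(x):=\Pr(S_t=x),\qquad q_t:=\max_xp_t(x),\qquad G_n:=\sum_{0\le t<n}p_t(0).
$$
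All intervals are intervals of integers, and $B_L:=[0,L)^d$. Shannon entropy and mutual information are denoted by $H$ and $I$. The constants $c,C>0$ may depend on the laws of the walk and the scenery.

\begin{df}
By a \emph{process of finite entropy} we mean a stationary process $V=(V_t)_{t\in\Z}$ with a countable alphabet and $H(V_0)<\infty$. If its entropy rate is $h(V)$, its \emph{excess entropy} at time $n$ is
$$
\Ex_n(V):=H(V_{[0,n)})-nh(V).
$$
\end{df}

An i.i.d.\ process has excess entropy $0$. The tail condition which we will use is
\begin{equation}\label{e.log}
\E\big[(\log(1+|X_0|))^{\rho}\big]<\infty\quad\mbox{for some }\rho>2/d.
\end{equation}

We end this subsection by recalling that $h=\inf_FH(\xi(0)\mid\xi_F)$, where $F$ ranges over the finite subsets of the lexicographic past of $0$. The chain rule therefore gives, for every such $F$ and every finite $A\subseteq\Z^d$,
\begin{equation}\label{e.sets}
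h|A|\le H(\xi_A)\le |A|\,H(\xi(0)\mid\xi_F)+|\{x\in A:x+F\not\subseteq A\}|\log|\mathbb A|.
\end{equation}

\subsection{Earlier results}

\subsubsection{The Bernoulli property}

For i.i.d.\ sceneries, $Z$ is always a $K$-automorphism \cite{Mei}. Kalikow \cite{Kal} proved that it is not Bernoulli for simple random walk on $\Z$, and Rudolph \cite{Rud} extended this to asymptotically Brownian cocycles. Den Hollander and Steif \cite{dHS} proved that $Z$ is Bernoulli for every transient walk. They also proved that it is not Bernoulli for a recurrent walk which has a moment of some positive order and satisfies a further technical condition. They conjectured that the latter condition always holds; see the first question in their survey \cite{dHS2}. Our argument does not need it.

Infinite clusters do not by themselves destroy the Bernoulli property. Sly and Zhang \cite{SZ}, answering a question from \cite{ST}, showed that the extremal stationary distributions of the voter model in $d\ge3$ are Bernoulli.

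\subsubsection{The isomorphism problem}

That $h$ is an invariant of the \emph{one-sided} process was proved for simple random walk on $\Z$ by Heicklen, Hoffman and Rudolph \cite{HHR}, and in greater generality by Ball \cite{Ball}. For the two-sided process, Aaronson \cite{Aar} treated isomorphisms \emph{which preserve the factor of steps}, for walks attracted to stable laws of index in $(1,2]$. Deligiannidis and Kosloff \cite{DK} did the same for planar walks of finite variance and for Cauchy walks.

The work closest to ours is that of Austin \cite{Aus}, who removed the restriction on the isomorphism. His theorem covers simple random walk on $\Z$ and, more generally, real-valued H\"older cocycles over Gibbs measures which satisfy an invariance principle for local times. His invariant is a version of the mutual information between past and future which is robust under Hamming errors. Its computation rests on Brownian local time and, as noted in \cite{DK}, does not apply in the plane. Lakrec \cite{Lak} studied a related reconstruction problem with adversarial errors.

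We use two ideas from this literature. One is Austin's point of view that the scenery is the information shared by the past and the future. The other is the use of Cantor-like sets of times on which the walk is nearly injective, which originates in \cite{Kal} and is explicit in \cite{Aus}.

\subsubsection{The color process alone}

Hoffman \cite{Hof} proved that $\Phi_{1/2}(\nu)$ is not Bernoulli for simple random walk on $\Z$, by combining Kalikow's theorem with Matzinger's scenery reconstruction \cite{Mat}. We know of no earlier result of this kind in the plane.

The papers \cite{Kal}, \cite{Rud} and \cite{Hof} also rule out the weaker property of being loosely Bernoulli. We consider neither that property nor real-valued cocycles.

\subsection{Summary of paper}

In Section~\ref{s.general}, we prove a lower bound on the excess entropy of any process which carries enough information about the scenery around the walker; see Theorem~\ref{t.general}. In this section the steps need only be stationary.

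Section~\ref{s.main} contains our main result, Theorem~\ref{t.main}. It says that for a recurrent walk satisfying \eqref{e.log},
$$
\min_V\ \liminf_{n\to\infty}\frac{\Ex_n(V)}{r_n}=h,
$$
where $V$ ranges over the processes of finite entropy which have $Z$ as a factor. The consequences for isomorphism and for the Bernoulli property are in Corollary~\ref{c.main}.

In Section~\ref{s.color}, we turn to the color process. Theorem~\ref{t.color} says that for walks of finite variance and every $p\in(0,1)$, $\Phi_p(\nu)$ is Bernoulli if and only if the walk is transient.

In Section~\ref{s.example}, we construct recurrent walks, with all logarithmic moments of order less than $2/d$, for which $Z$ is Bernoulli; see Theorem~\ref{t.example}. Some questions are collected in Section~\ref{s.ques}.

\section{A general lower bound for the excess entropy}\label{s.general}

In this section only, $X$ is an arbitrary stationary $\Z^d$-valued process, still independent of $\xi$. We assume that for some $0<\gamma<\beta\le1$,
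\begin{equation}\label{e.hyp}
r_n=o(n),\qquad H(S_t)\le Ct^{\gamma},\qquad q_t\le Ct^{-\beta}\qquad(t\ge1).
\end{equation}

We say that $V$ is \emph{jointly stationary} with $(X,\xi)$ if $(V_t,X_t,\theta_{S_t}\xi)_{t\in\Z}$ is stationary. If $V$ has one of $Z$, $(\pi,Y)$ or $Y$ as a factor, then we couple $V$ and $(X,\xi)$ conditionally independently given that factor. They are then jointly stationary, and the factor in question is a function of $V$. Throughout, $\psi(y):=1-e^{-y}$.

\begin{thm}\label{t.general}
Assume \eqref{e.hyp}, and let $V$ be a process of finite entropy which is jointly stationary with $(X,\xi)$.

{\bf (A).} Suppose that $H(\xi_{B_L}\mid V)=o(L^d)$. Then for every positive sequence $(\lambda_n)$ with $\liminf\lambda_nG_n>0$,
$$
\Ex_n(V)\ge h\,\E\sum_x\psi(\lambda_n\ell_n(x))-o(\lambda_nn).
$$
In particular, $\liminf\Ex_n(V)G_n/n\ge h/4$.

{\bf (B).} Suppose that $\xi$ is i.i.d., that $H(S_t)\le C\log(2t)$ and that $I(\xi_{B_L};V)/\log L\to\infty$. Then $\liminf\Ex_n(V)G_n/n>0$.
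\end{thm}

The hypotheses involve the whole bi-infinite sequence $V$, and nothing is assumed about how much of it one must read in order to learn $\xi_{B_L}$. This is why the theorem applies to arbitrary measurable factor maps.

The idea of the proof is as follows. At each time, $V$ supplies a picture of the scenery around the walker. To assemble these pictures we have to be told where they were taken. If we use only the pictures taken along a few translates of a Cantor set of times, then they cover most of the range, while their locations have much less entropy than their contents.

\subsection{Two entropy inequalities}

Let $V$ be as in Theorem~\ref{t.general}.

\begin{lma}\label{l.excess}
For all $n\ge1$, $\ \Ex_n(V)\ge I(V_{[0,n)};\xi)-H(S_n)$.
\end{lma}

\pf Fix a finite $B\subseteq\Z^d$ and let $V^j:=V_{[jn,(j+1)n)}$ and $W^j:=(\theta_{S_{jn}}\xi)_B$. By joint stationarity,
$$
H(V^0,\dots,V^{k-1})\le H(W^0,\dots,W^{k-1})+kH(V^0\mid\xi_B).
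$$
The positions $(S_{jn})_{j<k}$ have entropy at most $kH(S_n)$. Given these, the $W^j$ are determined by the scenery on $\{S_{jn}:j<k\}+B$. Hence
$$
H(W^0,\dots,W^{k-1})\le kH(S_n)+r_{kn}|B|\log|\mathbb A|.
$$
Dividing by $k$ and letting $k\to\infty$ yields $nh(V)\le H(S_n)+H(V^0\mid\xi_B)$. Now let $B\uparrow\Z^d$.\qed

\begin{lma}\label{l.sample}
Let $m\ge0$, let $T\subseteq[m,n-m)$ and $B\subseteq\Z^d$ be finite deterministic sets, and let $S_T:=\{S_t:t\in T\}$. Then
$$
I(V_{[0,n)};\xi)\ge h\,\E|S_T+B|-|T|\,H(\xi_B\mid V_{[-m,m]})-H((S_t)_{t\in T}).
$$
\end{lma}

\pf Write $U:=V_{[0,n)}$, $P:=(S_t)_{t\in T}$ and $W:=((\theta_{S_t}\xi)_B)_{t\in T}$. Since $W$ is a function of $(P,\xi)$,
$$
I(U;\xi)+H(P)\ge I(U,P;\xi)\ge I(U;\xi\mid P)\ge I(U;W\mid P)\ge H(W\mid P)-H(W\mid U).
$$
As $P$ and $\xi$ are independent, \eqref{e.sets} gives $H(W\mid P)\ge h\,\E|S_T+B|$. Finally,
$$
H(W\mid U)\le\sum_{t\in T}H\big((\theta_{S_t}\xi)_B\mid V_{[t-m,t+m]}\big)=|T|\,H(\xi_B\mid V_{[-m,m]})
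$$
by joint stationarity.\qed

\subsection{Sampling along Cantor sets}

Fix integers $a\ge2$ and $b\ge2a$ such that $\alpha:=\log a/\log b$ lies in $(\gamma,\beta)$. For integers $u,k\ge1$, let
$$
\Cc=\Cc(u,k):=\Big\{u\sum_{i=0}^{k-1}e_ib^i:\ e_i\in\{0,\dots,a-1\}\Big\},
\qquad
\eta(u):=\sum_{i\ge0}a^{-i}\max_{1\le t\le ub^i}H(S_t).
$$
Then $|\Cc|=a^k$ and $\Cc\subseteq[0,ub^k)$. Since $b^\gamma<a$, we have $\eta(u)\le Cu^\gamma$. If $H(S_t)\le C\log(2t)$, then $\eta(u)\le C\log(2u)$.

\begin{lma}\label{l.cantor}
We have $H((S_s)_{s\in\Cc})\le|\Cc|\,\eta(u)$ and $\sum_{s\ne s'\in\Cc}q_{|s-s'|}\le C|\Cc|u^{-\beta}$.
\end{lma}

\pf Say that two elements of $\Cc$ split at level $i$ if $i$ is the highest place where their digits differ. At most $a^{k-i}$ pairs of consecutive elements split at level $i$, and each such pair is at distance at most $ub^i$. Adding the entropies of the corresponding increments of $S$ gives the first bound.

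Any two elements which split at level $i$ are at distance at least $ub^i/2$, because $b\ge2a$. A given element splits at level $i$ from at most $a^{i+1}$ others. Since $a<b^\beta$, we have $\sum_ia^{i+1}(ub^i/2)^{-\beta}\le Cu^{-\beta}$, which gives the second bound.\qed

\begin{prop}\label{p.key}
Fix a finite nonempty $B\subseteq\Z^d$ and an integer $u\ge1$. If $\liminf\lambda_nG_n>0$, then as $n\to\infty$,
$$
\Ex_n(V)\ge h\,\E\sum_x\psi(\lambda_n\ell_n(x))-\lambda_nn\left(\frac{H(\xi_B\mid V)+\eta(u)}{|B|}+C|B|u^{-\beta}+o(1)\right),
$$
where $C$ does not depend on $B$ or $u$.
\end{prop}

\pf Fix $m$ and write $\lambda=\lambda_n$. By \eqref{e.hyp}, $\lambda n\ge cn^\beta/\log n$ for large $n$. Let $N=a^k$ be the smallest power of $a$ which is at least $n^\gamma\log n$. Put
$$
\Cc:=\Cc(u,k),\qquad n_0:=n-2m-ub^k,\qquad J:=\left\lceil\frac{\lambda n}{N|B|}\right\rceil .
$$
Since $b^k=N^{1/\alpha}$ and $\gamma<\alpha<\beta$, we have $n_0\sim n$ and $JN|B|\sim\lambda n$.

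Let $\tau_1,\dots,\tau_J$ be uniform on $[m,m+n_0)$, independent of each other and of everything else, and let
$$
T:=\bigcup_{j=1}^J(\tau_j+\Cc)\subseteq[m,n-m).
$$
For each fixed value of the $\tau_j$, we have $|T|\le JN$ and, by Lemma~\ref{l.cantor},
\begin{equation}\label{e.cost}
H((S_t)_{t\in T})\le J\big(Cn^\gamma+N\eta(u)\big)=JN\big(\eta(u)+o(1)\big).
\end{equation}

We next estimate the size of $S_T+B$. Let $\Pr_\tau$ and $\E_\tau$ refer to the $\tau_j$ alone, with the walk fixed. Let $M_x$ be the number of $s\in\Cc$ with $x\in S_{\tau_1+s}+B$. Then
\begin{equation}\label{e.hit}
\Pr_\tau(x\in S_T+B)\ge\psi\big(J\Pr_\tau(M_x\ge1)\big).
\end{equation}
Let $w_t$ be the number of $s\in\Cc$ with $t-s\in[m,m+n_0)$. Then $0\le w_t\le N$, $\sum_{0\le t<n}w_t=Nn_0$ and $\E_\tau M_x=n_0^{-1}\sum_{0\le t<n}w_t{\bf 1}\{x\in S_t+B\}$. Using ${\bf 1}\{M_x\ge1\}\ge M_x-M_x(M_x-1)$, together with $n_0\le n$ and $JN/n\ge\lambda/|B|$, we get
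$$
J\Pr_\tau(M_x\ge1)\ge\frac{\lambda}{|B|}\sum_{z\in B}\ell_n(x-z)-\delta_x,
$$
where
$$
\delta_x:=\frac Jn\sum_{0\le t<n}(N-w_t){\bf 1}\{x\in S_t+B\}+J\,\E_\tau[M_x(M_x-1)]\ge0.
$$
Since $\E|(S_t+B)\cap(S_{t'}+B)|\le|B|^2q_{|t-t'|}$, Lemma~\ref{l.cantor} gives
$$
\E\sum_x\delta_x\le JN|B|\Big(\frac{n-n_0}{n}+C|B|u^{-\beta}\Big).
$$
The function $\psi$ is increasing, $1$-Lipschitz and concave on $[0,\infty)$. Hence the right hand side of \eqref{e.hit} is at least $|B|^{-1}\sum_{z\in B}\psi(\lambda\ell_n(x-z))-\delta_x$. Summing over $x$ and averaging over the walk,
\begin{equation}\label{e.cover}
\E|S_T+B|\ge\E\sum_x\psi(\lambda\ell_n(x))-\lambda n\big(C|B|u^{-\beta}+o(1)\big).
\end{equation}

Now apply Lemma~\ref{l.sample} for each value of the $\tau_j$ and average. Insert \eqref{e.cost} and \eqref{e.cover}, and then use Lemma~\ref{l.excess}, noting that $H(S_n)=o(\lambda n)$. This proves the claim with $H(\xi_B\mid V_{[-m,m]})$ in place of $H(\xi_B\mid V)$. The former decreases to the latter as $m\to\infty$, and $m$ was arbitrary.\qed

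\medskip\noindent{\bf Proof of Theorem~\ref{t.general}.} We have $\E\sum_x\ell_n(x)^2\le2nG_n$ and $\psi(y)\ge y-y^2/2$, and so
\begin{equation}\label{e.second}
\E\sum_x\psi(\lambda\ell_n(x))\ge\lambda n(1-\lambda G_n).
\end{equation}

{\bf (A).} Apply Proposition~\ref{p.key} with $B=B_L$ and $u=\lceil|B|^{1/\alpha}\rceil$. Each of $H(\xi_B\mid V)/|B|$, $\eta(u)/|B|$ and $|B|u^{-\beta}$ tends to $0$ as $L\to\infty$, which gives the first statement. For the second, take $\lambda_n=1/(2G_n)$ and use \eqref{e.second}.

{\bf (B).} Take $B=B_L$ with $L\ge2$, $u=\lceil|B|^{2/\beta}\rceil$ and $\lambda_n=1/(|B|G_n)$. Since $h|B|=H(\xi_B)$, Proposition~\ref{p.key} and \eqref{e.second} give
$$
\Ex_n(V)\ge\frac{n}{|B|^2G_n}\Big(I(\xi_B;V)-C\log L-o(1)\Big),
$$
with $C$ independent of $L$. Choose $L$ so that $I(\xi_B;V)>C\log L$.\qed

\medskip
The fourth question in \cite{dHS2} asks for conditions on a stationary sequence of steps under which $Z$ is not Bernoulli. The following condition involves no mixing assumption.

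\begin{cor}
If $X$ is stationary and satisfies \eqref{e.hyp}, $S$ visits every site a.s., and $h>0$, then $Z$ is not Bernoulli.
\end{cor}

\pf Otherwise $Z$, which has finite entropy, is a factor of an i.i.d.\ process $V$ of finite entropy. Since $Z$ determines $\xi$, Theorem~\ref{t.general}(A) applies and contradicts $\Ex_n(V)=0$.\qed

\section{The isomorphism problem for recurrent walks}\label{s.main}

From now on the steps are again i.i.d. In the first subsection we state the main theorem and derive its consequences, and in the second we prove it.

\subsection{The invariant}

\begin{thm}\label{t.main}
Consider a recurrent random walk on $\Z^d$ satisfying \eqref{e.log} and a stationary scenery of entropy $h$.

{\bf (A).} We have $\lim_{n\to\infty}\Ex_n(Z)/r_n=h$.

{\bf (B).} If $V$ is a process of finite entropy which has $Z$, or merely $(\pi,Y)$, as a factor, then
$$
\liminf_{n\to\infty}\frac{\Ex_n(V)}{r_n}\ge h.
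$$
\end{thm}

In the next statement, primes refer to a second walk and scenery, possibly in a different dimension.

\begin{cor}\label{c.main}
Assume that all walks satisfy \eqref{e.log} and all sceneries have positive entropy.

(i). Suppose that both walks are recurrent. If $(\pi',Y')$ is a factor of $Z$, then $\liminf hr_n/(h'r_n')\ge1$. Hence, if $Z$ and $Z'$ are isomorphic, or if $(\pi,Y)$ and $(\pi',Y')$ are isomorphic, then
$$
\lim_{n\to\infty}\frac{hr_n}{h'r_n'}=1.
$$

(ii). For a fixed recurrent walk and i.i.d.\ sceneries, $Z$ and $Z'$ are isomorphic if and only if $h=h'$. Also, $\Pr_{\nu,p}$ and $\Pr_{\nu,p'}$ are isomorphic if and only if $p'\in\{p,1-p\}$.

(iii). For an i.i.d.\ scenery, each of $Z$ and $(\pi,Y)$ is Bernoulli if and only if the walk is transient.
\end{cor}

\pf (i). Apply part (B) to the primed system with $V=Z$, and part (A) to $Z$. Under either isomorphism, $(\pi',Y')$ is a factor of $Z$ and $(\pi,Y)$ is a factor of $Z'$.

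(ii). Necessity follows from (i). If $h=h'$, the sceneries are isomorphic as $\Z^d$-actions by Ornstein's theorem \cite{OW}. Since $Z$ determines $(X,\xi)$, applying this isomorphism to $\xi$ and keeping $X$ gives an isomorphism from $Z$ to $Z'$. For $p'=1-p$, interchange the two colors.

(iii). The transient case is the theorem of \cite{dHS} quoted in the introduction. In the recurrent case both systems have finite entropy, and part (B) shows that $(\pi,Y)$ is not a factor of an i.i.d.\ process of finite entropy.\qed

\begin{remark}\label{r.constants}
For a centered walk on $\Z$ with variance $\sigma^2$, it is classical that $r_n\sim\sigma\sqrt{8n/\pi}$, so the invariant is $\sigma h$, in agreement with \cite{Aus}. For a centered walk on $\Z^2$ with covariance matrix $\Sigma$, one has $r_n\sim2\pi\sqrt{\det\Sigma}\,n/\log n$. Thus $h\sqrt{\det\Sigma}$, which was shown in \cite{DK} to be invariant under isomorphisms preserving the factor of steps, is invariant under all isomorphisms.
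\end{remark}

\subsection{Proof of the main theorem}

We begin with some elementary facts about the walk. Part (iv) is a F{\o}lner property of the range; an almost sure version for certain walks is in \cite{DK}.

\begin{lma}\label{l.walk}
Consider a recurrent random walk satisfying \eqref{e.log}.

(i). Condition \eqref{e.hyp} holds with $\gamma=1/\rho$ and $\beta=d/2$.

(ii). $n/(2G_n)\le r_n\le2n/G_n$.

(iii). For $\delta\in(0,1)$, $\ \E|\{x\in\Rc_n:\ell_n(x)\le\delta^2n/r_n\}|\le2\delta r_n$.

(iv). For every finite $F\subseteq\Z^d$, $\ \E|\{x\in\Rc_n:x+F\not\subseteq\Rc_n\}|=o(r_n)$.
\end{lma}

\pf Let $\tau$ be the first return time to $0$. By time reversal, the probability that a new site is visited at time $t$ is $\Pr(\tau>t)$. This decreases to $0$, and
$$
r_n=\sum_{0\le t<n}\Pr(\tau>t)=\E\min(\tau,n).
$$

(i). The above shows that $r_n=o(n)$. Comparison with the law proportional to $(1+|x|)^{-d-1}$ gives
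\begin{equation}\label{e.gibbs}
H(S_t)\le C+(d+1)\E\log(1+|S_t|).
\end{equation}
Here $\log(1+|S_t|)\le\log t+\max_{1\le i\le t}\log(1+|X_i|)$, and by \eqref{e.log} the maximum has expectation at most $Ct^{1/\rho}$. Finally, the support of $\mu$ lies in no affine hyperplane: one through $0$ is excluded since the support generates $\Z^d$, and any other by recurrence. The standard concentration bound $q_t\le Ct^{-d/2}$ therefore holds (see Section 7 of \cite{Spi}).

(ii). By Cauchy--Schwarz, $n^2\le r_n\E\sum_x\ell_n(x)^2\le2nG_nr_n$. By the Markov property at first visits, $2n=\E\sum_x\ell_{2n}(x)\ge r_nG_n$.

(iii). By monotonicity of $\Pr(\tau>t)$, the sites first visited at times $t<n$ with $n-t\le\delta n$ contribute at most $\delta r_n$. Suppose that $x$ is first visited at an earlier time and that $\ell_n(x)\le j:=\lfloor\delta^2n/r_n\rfloor$. Then the lengths of the first $j$ excursions from $x$, each truncated at $n$, add up to at least $\delta n$. By Markov's inequality, this has conditional probability at most $jr_n/(\delta n)\le\delta$.

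(iv). Decomposing according to first visits, the expectation is at most $m+r_n\Pr(F\not\subseteq\Rc_m)$ for every $m$. Since the walk visits every site, $r_n\to\infty$ and $\Pr(F\not\subseteq\Rc_m)\to0$.\qed

\medskip
The next lemma says that the RER remembers the geometry of $\Z^d$ up to finitely many symmetries.

\begin{lma}\label{l.rigid}
For a recurrent random walk, $\sup_LH(\xi_{B_L}\mid\pi,Y)<\infty$.
\end{lma}

\pf Choose $\eps>0$ so small that the finite symmetric set $F:=\{x\ne0:\mu(x)+\mu(-x)\ge\eps\}$ generates $\Z^d$, and let $\Gamma$ be the corresponding Cayley graph. The clusters of $\pi$ are in bijection with the sites of $\Z^d$. If the clusters $\phi,\phi'$ correspond to $x,x'$, then the limiting proportion of positive $t\in\phi$ with $t+1\in\phi'$ is a.s.\ $\mu(x'-x)$. Thus $\pi$ determines a graph on its clusters, rooted at the cluster of time $0$, which is a copy of $\Gamma$ rooted at $0$. Consequently, $(\pi,Y)$ determines $\xi$ up to an automorphism $g$ of $\Gamma$ which fixes $0$.

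The coordinates of such a $g$ are harmonic for simple random walk on $\Gamma$. For each $z$, the function $g(\cdot+z)-g$ is bounded and harmonic, and hence constant by the Choquet--Deny theorem. So $g$ is additive and is determined by the permutation which it induces on $F$. The conditional entropy is therefore at most $\log|F|!$.\qed

\medskip\noindent{\bf Proof of Theorem~\ref{t.main}.} {\bf (A).} We have
$$
H(Z_{[0,n)})=nH(X_0)+\sum_A\Pr(\Rc_n=A)H(\xi_A).
$$
By \eqref{e.sets} and Lemma~\ref{l.walk}(iv), the sum is $(h+o(1))r_n$. Since $r_n=o(n)$, the entropy rate of $Z$ is $H(X_0)$, and the claim follows.

{\bf (B).} Fix $\delta\in(0,1/2)$ and let $\lambda_n:=r_n/(\delta^3n)$. By Lemmas~\ref{l.walk}(i,ii) and~\ref{l.rigid}, Theorem~\ref{t.general}(A) applies. Together with Lemma~\ref{l.walk}(iii), it gives
$$
\Ex_n(V)\ge h\,\psi(1/\delta)(1-2\delta)r_n-o(r_n).
$$
Now let $\delta\to0$.\qed

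\section{When is the color process Bernoulli?}\label{s.color}

In this section, $\xi$ is i.i.d.\ and $\{0,1\}$-valued with density $p\in(0,1)$, and we observe only $Y$.

\begin{thm}\label{t.color}
Suppose that $\E|X_0|^2<\infty$ and let $p\in(0,1)$. Then $\Phi_p(\nu)$ is Bernoulli if and only if the walk is transient. In the recurrent case, every process $V$ of finite entropy which has $Y$ as a factor satisfies $\liminf\Ex_n(V)/r_n>0$.
\end{thm}

We do not need to reconstruct the scenery from $Y$. By Theorem~\ref{t.general}(B), the following small amount of information is enough.

\begin{prop}\label{p.info}
For a recurrent walk with $\E|X_0|^2<\infty$, we have $I(\xi_{B_L};Y)\ge c(\log L)^2$ for all large $L$.
\end{prop}

\noindent{\bf Proof of Theorem~\ref{t.color}.} The transient case follows from \cite{dHS}. In the recurrent case, Lemma~\ref{l.walk} applies and \eqref{e.gibbs} gives $H(S_t)\le C\log(2t)$. Since $I(\xi_{B_L};V)\ge I(\xi_{B_L};Y)$, the lower bound follows from Proposition~\ref{p.info}, Theorem~\ref{t.general}(B) and Lemma~\ref{l.walk}(ii). In particular, $V$ cannot be i.i.d.\qed

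\begin{remark}
By Theorem~\ref{t.main}(A) and Remark~\ref{r.constants}, the color process of planar simple random walk is not even a factor of simple random walk on $\Z$ in any finite-valued stationary scenery.
\end{remark}

The rest of the section is devoted to Proposition~\ref{p.info}. The walk now has mean zero and a nondegenerate covariance matrix, $d\le2$, and $q_t\le Ct^{-d/2}$. We will find many orthonormal polynomials in the scenery at distance about $\sqrt n$ from the origin, each slightly correlated with a polynomial in $Y$. In the plane, a linear statistic has squared correlation of order $1/\log n$, which is too small. Polynomials of degree $8$, built on three different scales, turn out to have squared correlations adding up to order at least $\log n$.

Linear statistics of the colors were used by Benjamini and Kesten \cite{BK} to distinguish sceneries. The idea of passing to higher degree in a marginal situation comes from the work of Lacoin \cite{Lac} and Berger and Lacoin \cite{BL} on directed polymers.

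\subsection{Polynomial statistics}

Let $\sigma_x:=(\xi(x)-p)/\sqrt{p(1-p)}$ and $\sigma_A:=\prod_{x\in A}\sigma_x$. The $\sigma_A$, for $A$ finite, form an orthonormal basis for the square integrable functions $f$ of the scenery. Write $\hat f(A)$ for the coefficients, $\|\cdot\|$ for the $L^2$ norm, and
$$
D_xf:=\sum_{A\ni x}\hat f(A)\sigma_A,\qquad \tn f:=\sum_x\|D_xf\|.
$$
The seminorm $\tn\cdot$ is translation invariant and vanishes on constants. By Cauchy--Schwarz, $|{\rm Cov}(f,g)|\le\sum_x\|D_xf\|\|D_xg\|$, and so
\begin{equation}\label{e.cov}
\sum_z|{\rm Cov}(f,g\circ\theta_z)|\le\tn f\,\tn g.
\end{equation}
All functions below have degree at most $8$. For these, hypercontractivity (Chapter 10 of \cite{OD}) gives $\|f\|_{L^4}\le C\|f\|$, with $C$ depending only on $p$. It follows that
\begin{equation}\label{e.prod}
\|fg\|\le C\|f\|\|g\|,\qquad \tn{fg}\le C\big(\tn f\,\|g\|+\|f\|\,\tn g\big).
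\end{equation}
For the second inequality, note that $fg$ differs from $(D_xf)g+(f-D_xf)D_xg$ by a function which does not depend on $\xi(x)$, and that $D_x$ is an orthogonal projection annihilating such functions.

\begin{df}
A \emph{statistic of length} $k$ is a polynomial $U$ in $\sigma_{S_0},\dots,\sigma_{S_{k-1}}$, with deterministic coefficients and mean zero. We write $U^{(t)}$ for the same polynomial in $\sigma_{S_t},\dots,\sigma_{S_{t+k-1}}$.
\end{df}

A statistic is a function of $Y$. We also view it as a function $U(X;\xi)$ of the steps $X_1,\dots,X_k$ and the scenery, and write $\E_X$ for the average over the steps with the scenery fixed. Let
$$
U^+(\xi):=\E_XU(X;\xi),\qquad U^-(\xi):=\E_XU(X;\theta_{-S_k}\xi).
$$
These are the conditional expectations of $U$ given the scenery as seen at time $0$ and at time $k$. In addition to $\|U\|:=(\E U^2)^{1/2}$, we keep track of
$$
\fa(U):=\E_X\tn{U(X;\cdot)},\qquad \fb(U):=\max_\pm\tn{U^\pm},\qquad \fc(U):=\max_\pm\|U^\pm\|.
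$$
Clearly $\fb(U)\le\fa(U)$.

We use two operations. If $U$ has length $k$ and $K=Mk$ with $M$ a positive integer, let
$$
\Sigma_KU:=\sum_{i=M}^{2M-1}U^{(ik)}.
$$
This involves only the times in $[K,2K)$, and we regard it as having length $4K$. If $A$ and $A'$ have length $4K$, let
$$
A*A':=A\,A'^{(4K)}-\E\big[A\,A'^{(4K)}\big],
$$
which we regard as having length $8K$.

\begin{lma}\label{l.calculus}
(i). If $U$ has length $k$, $K=Mk$ and $A=\Sigma_KU$, then
$$
\|A\|^2\le M\Big(3\|U\|^2+2\fb(U)^2\sum_{j=1}^Mq_{jk}\Big),
$$
$$
\fa(A)\le M\fa(U),\qquad \fb(A)\le M\fb(U),\qquad \fc(A)\le M\sqrt{q_K}\,\fb(U).
$$
(ii). If $W=A*A'$, then
\begin{align*}
\|W\|&\le C\|A\|\|A'\|,\qquad\fa(W)\le C\big(\fa(A)\|A'\|+\|A\|\fa(A')\big),\\
\fb(W)&\le C\big(\fa(A)\fc(A')+\|A\|\fb(A')+\fc(A)\fa(A')+\fb(A)\|A'\|\big).
\end{align*}
\end{lma}

\pf (i). The scenery $\theta_{S_k}\xi$ is independent of the steps. Conditioning on it, we get for $t\ge0$
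$$
\E\big[U\,U^{(k+t)}\big]=\sum_zp_t(z)\,{\rm Cov}(U^-,U^+\circ\theta_z).
$$
By \eqref{e.cov}, this is at most $q_t\fb(U)^2$ in absolute value. Using Cauchy--Schwarz for equal or adjacent blocks, we obtain the bound on $\|A\|$. The bounds on $\fa$ and $\fb$ follow from the triangle inequality and translation invariance. Finally, $A^\pm$ is a sum of $M$ functions of the form $\sum_zp_t(z)U^\pm\circ\theta_{\pm z}$ with $t\ge K$. By \eqref{e.cov}, each has squared norm at most $q_t\fb(U)^2\le q_K\fb(U)^2$.

(ii). Fix the steps and apply \eqref{e.prod}. By translation invariance, the two scenery norms of $A'^{(4K)}$ depend only on the steps after time $4K$, while those of $A$ depend only on the steps up to time $4K$. The averages over the steps therefore factorize, which gives the first two bounds. For the third, averaging over the later steps first shows that, up to an additive constant,
$$
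W^+=\E_X\big[A(X;\cdot)\,(A'^+\circ\theta_{S_{4K}})\big].
$$
Hence \eqref{e.prod} gives $\tn{W^+}\le C(\fa(A)\fc(A')+\|A\|\fb(A'))$. Averaging over the earlier steps first gives the symmetric bound for $W^-$.\qed

\medskip
Regard $\sigma_0$ as a statistic of length $1$, so that $\|\sigma_0\|=\fa(\sigma_0)=\fb(\sigma_0)=1$. Our building block is
$$
P_k:=(\Sigma_k\sigma_0)*(\Sigma_k\sigma_0).
$$
In the plane we need a better bound on $\fb(P_k)$ than Lemma~\ref{l.calculus} provides.

\begin{lma}\label{l.pair}
If $d=2$ and $k\ge4$, then $\fb(P_k)\le Ck^{3/2}$.
\end{lma}

\pf Up to an additive constant, $P_k^+$ is a sum of $k^2$ functions
$$
f=\sum_{x,z}a(x,z)\sigma_x\sigma_z,\qquad a(x,z)=p_s(x)p_t(z-x),\qquad s,t\in[k,5k].
$$
The same holds for $P_k^-$, with the walk replaced by its negative. So it suffices to show that $\tn f\le Ck^{-1/2}$. We have
$$
\|D_yf\|\le C\big(\|a(y,\cdot)\|_{\ell^2}+\|a(\cdot,y)\|_{\ell^2}\big),
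$$
and $\sum_y\|a(y,\cdot)\|_{\ell^2}=\|p_t\|_{\ell^2}\le\sqrt{q_t}\le Ck^{-1/2}$.

For the other term, let $\omega(y):=1+|y|^2/k$. If $S_s=y$, then one of the two halves of the walk has displacement at least $|y|/2$. Applying Chebyshev's inequality to this half and the bound on $q$ to the other gives $p_s(y)\le C/|y|^2$. Thus $p_s(y),p_t(y)\le C/(k\omega(y))$. Since one of $|x|$ and $|y-x|$ is at least $|y|/2$, it follows that
$$
\|a(\cdot,y)\|_{\ell^2}^2\le p_{s+t}(y)\max_xa(x,y)\le\frac{C\,p_{s+t}(y)}{k^2\omega(y)}.
$$
By Cauchy--Schwarz,
$$
\sum_y\|a(\cdot,y)\|_{\ell^2}\le\frac Ck\big(\E\,\omega(S_{s+t})\big)^{1/2}\Big(\sum_y\omega(y)^{-2}\Big)^{1/2}\le Ck^{-1/2},
$$
as required.\qed

\subsection{Correlations between the colors and the scenery}

Let $n=4^N$ with $N$ large. We define a set $\Kc$ of vectors $\kappa=(k_1,\dots,k_{m-1})$ whose entries are powers of $4$. If $d=1$, we take $m=2$ and require $\log_4k_1\in[N/200,N/100]$. If $d=2$, we take $m=8$ and require
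\begin{gather*}
\log_4k_i\in[\sqrt N/2,\sqrt N]\quad(i=1,3,5,7),\\
\log_4k_i\in[N/400,N/300]\quad(i=2,6),\qquad \log_4k_4\in[N/200,N/100].
\end{gather*}
Thus $|\Kc|\ge cN$ if $d=1$ and $|\Kc|\ge cN^5$ if $d=2$. In both cases $|\Kc|\le N^5$ and $k_i\le n^{1/100}$.

Let $Q(k):=[\sqrt k,2\sqrt k)^d$. Let $\Ac_\kappa$ be the family of sets $\{x_1,\dots,x_m\}$ with $x_1\in Q(n)$ and $x_{i+1}-x_i\in Q(k_i)$ for $1\le i<m$. Such a set determines the order of its points, and it also determines $\kappa$. Hence $|\Ac_\kappa|=\Pi_\kappa^{d/2}$, where $\Pi_\kappa:=nk_1\cdots k_{m-1}$, and the functions
$$
g_\kappa:=|\Ac_\kappa|^{-1/2}\sum_{A\in\Ac_\kappa}\sigma_A,\qquad\kappa\in\Kc,
$$
are orthonormal. They depend only on the scenery in $\Lambda_n:=[\sqrt n,3\sqrt n)^d$.

\begin{lma}\label{l.corr}
For each $\kappa\in\Kc$ there is a function $F_\kappa$ of $Y$ with $\|F_\kappa\|=1$ and $\E[F_\kappa g_\kappa]\ge\eps$, where $\eps=c$ if $d=1$ and $\eps=cN^{-2}$ if $d=2$. In particular, $|\Kc|\eps^2\ge cN$.
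\end{lma}

\pf Write $[U,U']_K:=(\Sigma_KU)*(\Sigma_KU')$ and let
$$
F:=\begin{cases}\Sigma_nP_{k_1}&\mbox{if }d=1,\\[2pt]
\Sigma_n\big[\,[P_{k_1},P_{k_3}]_{k_2},\,[P_{k_5},P_{k_7}]_{k_6}\big]_{k_4}&\mbox{if }d=2.\end{cases}
$$
All lengths are powers of $2$, so this is well defined for large $N$. We will take $F_\kappa=F/\|F\|$.

Expanding, $F$ is the sum of $\sigma_{S_{t_1}}\cdots\sigma_{S_{t_m}}$ over a set of $\Pi_\kappa/8^{m-1}$ tuples $t_1<\dots<t_m$, plus products of fewer than $m$ factors. Each tuple has $t_1\in[n,2n)$ and $t_{i+1}-t_i\in(3k_i,5k_i)$. Fix the steps and a set $A$ of $m$ sites. A product of at most $m$ of the $\sigma_x$ has inner product $1$ with $\sigma_A$ if its sites are exactly those of $A$, and inner product $0$ otherwise. Hence
\begin{equation}\label{e.signal}
\E[Fg_\kappa]=|\Ac_\kappa|^{-1/2}\sum_{(t_1,\dots,t_m)}\Pr\big(\{S_{t_1},\dots,S_{t_m}\}\in\Ac_\kappa\big)\ge c\,\Pi_\kappa^{1-d/4}.
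\end{equation}
Here we used that the events $S_{t_1}\in Q(n)$ and $S_{t_{i+1}}-S_{t_i}\in Q(k_i)$ are independent and, by the central limit theorem, have probabilities bounded away from $0$. It remains to bound $\|F\|$.

{\bf Case 1:} $d=1$. Let $k=k_1$. Lemma~\ref{l.calculus} gives $\|\Sigma_k\sigma_0\|\le Ck^{3/4}$, and then $\|P_k\|\le Ck^{3/2}$ and $\fb(P_k)\le\fa(P_k)\le Ck^{7/4}$. With $M=n/(8k)$, it follows that
$$
\|F\|^2\le CM\big(k^3+k^{7/2}\sqrt{M/k}\big)\le C(nk)^{3/2}.
$$
Together with \eqref{e.signal}, this proves the claim.

{\bf Case 2:} $d=2$. Say that a statistic $U$ of length $k$ has \emph{size} $w$ if
$$
\|U\|\le Cw,\qquad\fa(U)\le Cw\sqrt k,\qquad\fb(U)\le Cw\sqrt{k/N}.
$$
The constant may grow with each operation, of which there are a bounded number. We make three observations.

First, if $1\le\log_4k\le\sqrt N$, then $P_k$ has size $k\sqrt N$. Indeed, Lemma~\ref{l.calculus}(i) gives $\|\Sigma_k\sigma_0\|^2\le Ck\sqrt N$ and $\fa(\Sigma_k\sigma_0)\le k$. The first two bounds then follow from Lemma~\ref{l.calculus}(ii), and the third is Lemma~\ref{l.pair}.

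Second, if $U$ has length $k$ and size $w$, and $K=Mk\le n$, then $\Sigma_KU$ has size $w\sqrt M$ and moreover
\begin{equation}\label{e.small}
\fc(\Sigma_KU)\le Cw\sqrt{M/N}.
\end{equation}
This follows from Lemma~\ref{l.calculus}(i), since $\sum_{j\le M}q_{jk}\le CN/k$ and $q_K\le C/K$.

Third, suppose that $A$ and $A'$ are obtained as in the second observation, with the same $K$ and with sizes $v$ and $v'$. Then $A*A'$ has size $vv'$, by \eqref{e.small} and Lemma~\ref{l.calculus}(ii).

Thus the squared size transforms in the same way as the number of tuples, except that each of the four $P_k$ contributes an additional factor $N$. We conclude that $\|F\|^2\le CN^4\Pi_\kappa$. Together with \eqref{e.signal}, this proves the claim.\qed

\medskip
To convert correlations into information, we use that the $g_\kappa$ are jointly subgaussian in a wide range.

\begin{lma}\label{l.subg}
If $n$ is large and $\varphi\in\R^{\Kc}$ satisfies $|\varphi|_1\le n^{1/10}$, then
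$$
\E\exp\Big(\sum_\kappa\varphi_\kappa g_\kappa\Big)\le\exp\Big(4\sum_\kappa\varphi_\kappa^2\Big).
$$
\end{lma}

\pf Each set in $\Ac_\kappa$ is contained in $x_1+[0,R)^d$, where $R:=\lceil14n^{1/200}\rceil$. Tile $\Z^d$ by cubes $\Delta$ of side $R$, and let $W_\Delta$ consist of those terms of $\sum_\kappa\varphi_\kappa g_\kappa$ which have $x_1\in\Delta$. The $W_\Delta$ are centered and orthogonal, so $\sum_\Delta\E W_\Delta^2=\sum_\kappa\varphi_\kappa^2$. Also, for large $n$,
$$
|W_\Delta|\le|\varphi|_1R^dn^{-d/4}n^{7d/400}\le C|\varphi|_1n^{-1/5}\le1/4.
$$
According to parity, the cubes fall into at most four classes, within each of which the $W_\Delta$ are independent. By H\"older's inequality, and since $e^y\le1+y+y^2$ for $|y|\le1$,
$$
\E\exp\Big(\sum_\Delta W_\Delta\Big)\le\prod_\Delta\big(\E e^{4W_\Delta}\big)^{1/4}\le\exp\Big(4\sum_\Delta\E W_\Delta^2\Big),
$$
which is the claim.\qed

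\medskip\noindent{\bf Proof of Proposition~\ref{p.info}.} Let $F_\kappa$ and $\eps$ be as in Lemma~\ref{l.corr}, and let $\tilde F_\kappa:=F_\kappa{\bf 1}\{|F_\kappa|\le n^{1/20}\}$. By H\"older's and Chebyshev's inequalities and hypercontractivity, for large $n$,
$$
\big|\E[(F_\kappa-\tilde F_\kappa)g_\kappa]\big|\le\|g_\kappa\|_{L^4}\,\Pr(|F_\kappa|>n^{1/20})^{1/4}\le Cn^{-1/40}\le\eps/2.
$$
Put $\varphi_\kappa:=\eps\tilde F_\kappa/16$. This is a function of $Y$, and $|\varphi|_1\le n^{1/10}$ for large $n$.

The relative entropy of a law $Q$ with respect to a law $P$ is at least $\int f\,dQ-\log\int e^f\,dP$ for every bounded $f$. We apply this with $Q$ the conditional law of $\xi_{\Lambda_n}$ given $Y$, $P$ its unconditional law, and $f=\sum_\kappa\varphi_\kappa g_\kappa$. Averaging over $Y$ and using Lemma~\ref{l.subg},
$$
I(\xi_{\Lambda_n};Y)\ge\sum_\kappa\big(\E[\varphi_\kappa g_\kappa]-4\E\varphi_\kappa^2\big)\ge|\Kc|\Big(\frac{\eps^2}{32}-\frac{\eps^2}{64}\Big)\ge c\log n.
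$$
The boxes $\Lambda_n$ with $n=16^j$ are disjoint, so the sceneries in them are independent. Therefore, for a fixed large $j_0$ and all large $L$,
$$
I(\xi_{B_L};Y)\ge\sum_{j\ge j_0:\ 3\cdot4^j\le L}I(\xi_{\Lambda_{16^j}};Y)\ge c(\log L)^2,
$$
finishing the proof.\qed

\section{Can a recurrent walk yield a Bernoulli process?}\label{s.example}

One might expect that \eqref{e.log} is an artifact of the proof and that recurrence always rules out the Bernoulli property. In this section, we show that this is not so. The walk is of the lacunary type used by Shepp \cite{She}. It makes rare jumps which are so long that, by changing only the jump, one can arrange to land in a prescribed piece of scenery.

\begin{thm}\label{t.example}
Let $d\in\{1,2\}$. There is a symmetric recurrent random walk on $\Z^d$ with
$$
\E\big[(\log(1+|X_0|))^\rho\big]<\infty\quad\mbox{for all }\rho\in(0,2/d)
$$
such that $Z$ is Bernoulli for every i.i.d.\ $\{0,1\}$-valued scenery. In particular, all clusters of $\nu$ are infinite, while $\Pr_{\nu,p}$ and $\Phi_p(\nu)$ are Bernoulli for all $p$.
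\end{thm}

\pf Each step has type $k\ge0$ with probability $\eps_k$, and a step of type $k$ is uniform on $[-L_k,L_k]^d$. Here $L_0=1$ and $\eps_0=1-\sum_{k\ge1}\eps_k$.

Suppose that $\eps_j$ and $L_j$ have been chosen for $1\le j<k$. This determines the law of the walk in which all steps of type at least $k$ are replaced by steps of type $0$. That walk is symmetric with bounded steps, so there is $n_k$ such that it returns to $0$ by time $n_k$ with probability at least $1-1/k$. In terms of $\eps_k$, define
$$
b_k:=\lceil kL_{k-1}\eps_k^{-1/2}\rceil,\qquad A_k:=[-b_k,b_k]^d,\qquad L_k:=4^{|A_k|}.
$$
Since $\log L_k=O(\eps_k^{-d/2})$ as $\eps_k\to0$, we can choose $\eps_k>0$ so small that
$$
\eps_k\le\frac1{4kn_k},\qquad\eps_k\le\frac{\eps_{k-1}}k\ \mbox{ if }k\ge2,\qquad\eps_k\big(\log(1+2L_k)\big)^{2/d-1/k}\le2^{-k}.
$$
The third condition gives the required moments. The second gives $\sum_{j>k}\eps_j\le\eps_k/k$. By the first, the walk returns to $0$ by time $n_k$ with probability at least $1-2/k$, and so it is recurrent.

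Fix $k$, and call a step of type at least $k$ a \emph{jump}. Let $Z^k$ be defined like $Z$, except that at every jump the scenery is replaced by an independent copy. Attaching a type, a step and a scenery to each time shows that $Z^k$ is a factor of an i.i.d.\ process. We will show that $Z^k\to Z$ in the $\bar d$-metric.

Let $\Delta(\xi)$ be the total variation distance between the empirical distribution of the patterns $(\theta_z\xi)_{A_k}$, $z\in[-L_k,L_k]^d$, and the law of $\xi_{A_k}$. A translate of $A_k$ meets at most $4|A_k|$ translates of $A_k$, so the frequency of a pattern $w$ has variance at most $4|A_k|\Pr(\xi_{A_k}=w)/L_k$. By Cauchy--Schwarz,
$$
\E\Delta(\xi)\le\big(2^{|A_k|}|A_k|/L_k\big)^{1/2}=\big(|A_k|2^{-|A_k|}\big)^{1/2}.
$$

We now couple $Z$ and $Z^k$ at positive times. First sample $\xi$, the types, and the steps which are not jumps; the latter two are shared by both processes. Then treat the jumps in order, each time conditioning on everything chosen so far. Suppose that the walker of $Z$ is at $x$ just before a jump of type $k$. We choose its jump $z$ uniformly, and a pattern $\zeta$ with the law of $\xi_{A_k}$, coupled so that $\zeta\ne(\theta_{x+z}\xi)_{A_k}$ has conditional probability $\Delta(\theta_x\xi)$. For a jump of higher type, we choose $z$ and $\zeta$ independently. Extend $\zeta$ by fresh i.i.d.\ colors outside $A_k$, and let $Z^k$ use the result as its new scenery, centered at its landing point. The jumps of $Z^k$, and its scenery before the first jump, are sampled independently.

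The conditional laws of $z$ and of $\zeta$ depend only on the type. Hence both processes have the correct distribution, and the walk of $Z$, together with the types, is independent of $\xi$. Given the types, the patterns at a jump of type $k$ therefore disagree with probability $\E\Delta(\xi)$.

We have $Z_t=Z_t^k$ unless one of the following occurs:
\begin{enumerate}
\item there is a jump at time $t$, or there is no jump in $[1,t]$;
\item the last jump before $t$ has type larger than $k$;
\item the last jump before $t$ has type $k$ and the patterns disagree there;
\item the displacement since the last jump lies outside $A_k$.
\end{enumerate}
The expected time since the last jump is at most $1/\eps_k$. By Chebyshev's inequality, the last event has probability at most $dL_{k-1}^2/(\eps_kb_k^2)\le2/k^2$. Hence
$$
\bar d(Z,Z^k)\le\limsup_{t\to\infty}\Pr(Z_t\ne Z_t^k)\le2\eps_k+\frac1k+\E\Delta(\xi)+\frac2{k^2},
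$$
which tends to $0$ as $k\to\infty$.

We finish with two theorems of Ornstein \cite{Orn}. A $\bar d$-limit of Bernoulli processes on a finite alphabet is Bernoulli, and a system generated by an increasing sequence of Bernoulli factors is Bernoulli (possibly with infinite entropy). By the first, $(X_t{\bf 1}\{|X_t|\le j\},Y_t)_{t\in\Z}$ is Bernoulli for each $j$. By the second, so is $Z$.\qed

\begin{remark}
For $d=1$, the steps of this walk have finite entropy by \eqref{e.gibbs}. So Theorem~\ref{t.main}(B) fails if \eqref{e.log} is replaced by $H(X_0)<\infty$.
\end{remark}

\section{Questions and further directions}\label{s.ques}

We close with some problems which our methods leave open.

\begin{question}
Is there a necessary and sufficient condition on $\mu$, with no tail assumption, for random walk in i.i.d.\ scenery to be Bernoulli?
\end{question}
\begin{remark}
Sections~\ref{s.general} and~\ref{s.example} suggest that such a condition should compare $H(S_n)$ with $r_n$.
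\end{remark}

\begin{question}
Consider two recurrent walks satisfying \eqref{e.log}, in i.i.d.\ sceneries. Suppose that $H(X_0)=H(X_0')$ and $hr_n\sim h'r_n'$. Must $Z$ and $Z'$ be isomorphic? A test case is a planar walk of finite variance and a Cauchy walk on the line.
\end{question}

\begin{question}
Is $\Phi_p(\nu)$ non-Bernoulli for every recurrent walk satisfying \eqref{e.log}?
\end{question}
\begin{remark}
If the steps have a moment of some positive order, then by Theorem~\ref{t.general}(B) it suffices to show that $I(\xi_{B_L};Y)/\log L\to\infty$.
\end{remark}

\begin{question}
For walks and sceneries as in Corollary~\ref{c.main}(i), is the order of growth of $r_n$ an invariant of the Kakutani equivalence class of $Z$?
\end{question}

\end{document}
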